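\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\Ci}{{\mathbf C}_\infty}
\newcommand{\Ql}{\overline{\mathbf Q}_\ell}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\TT}{{\mathcal T}}
\renewcommand{\P}{{\mathbf P}}

\begin{document}

\title{Automorphisms of modular curves over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G09, 11G18, 14H37, 14G22}
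\maketitle

\section{Introduction}

Let $F$ be a global function field of characteristic $p$ with field of
constants $\F_q$, and let $\infty$ be a place of $F$. Write $K$ for the
completion $F_\infty$, write $\Ci$ for the completion of an algebraic closure
of $K$, and let $\Omega=\Ci\setminus K$ be the Drinfeld half plane. Let $B$ be
a quaternion algebra over $F$, possibly $M_2(F)$, together with an isomorphism
$B\otimes_FK\cong M_2(K)$. We denote by $G$ the algebraic group of elements of
reduced norm one in $B$, and by $\A_f$ the ring of adeles of $F$ away from
$\infty$. By a \emph{congruence group} we mean a subgroup
\[ \Gamma\subset B^\times/F^\times\subset\PGL_2(K) \]
which contains with finite index the image of $G(F)\cap U$, for some compact
open subgroup $U$ of $G(\A_f)$. The quotient $\Gamma\backslash\Omega$ is a
smooth connected algebraic curve over $\Ci$, and we let $X_\Gamma$ be its
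smooth completion. For $B=M_2(F)$ we obtain the Drinfeld modular curves
\cite{dr1}. For a division algebra $B$ there are no cusps, and we obtain the
modular curves of $\mathcal D$-elliptic sheaves, or Drinfeld--Stuhler curves
\cite{lrs}\cite{bl-st}. In both cases all level structures and all
Atkin--Lehner quotients are allowed.

A morphism $X_{\Gamma_1}\to X_{\Gamma_2}$ is called \emph{modular} if it is
induced by an element $\tau\in\PGL_2(K)$ with
$\tau\Gamma_1\tau^{-1}\subset\Gamma_2$. Other nonconstant morphisms are called
\emph{exceptional}. (All morphisms are taken over $\Ci$.) Thus the modular
automorphisms of $X_\Gamma$ form the group $N(\Gamma)/\Gamma$, where
$N(\Gamma)$ is the normalizer of $\Gamma$ in $\PGL_2(K)$.

Exceptional automorphisms are expected to occur only in small genus. Over
$\mathbf Q$ this is a theorem for $X_0(N)$ \cite{ogg}\cite{ke-mo} and for the
Fricke quotients of prime level \cite{ba-ha}. It was conjectured for Shimura
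curves by Kontogeorgis and Rotger \cite{ko-ro}, and for arbitrary modular
curves by Dose, Lido and Mercuri \cite[Conj.~1.1]{dlm}. Over function fields,
the results known to us concern particular families over $\F_q(T)$.
Cornelissen, Kato and Kontogeorgis \cite{ckk} determined the automorphisms of
the curves of full level, under mild restrictions on $q$. Hyperelliptic
involutions were studied by Schweizer \cite{sch} for $X_0(\mathfrak n)$, and by
Papikian \cite{pap} for the curves attached to maximal orders in division
algebras. In this paper we prove the function field form of the two
conjectures for all congruence groups, with a bound that depends on nothing but
the field of constants:

\begin{thm}\label{thm:aut}
There is an absolute, effectively computable constant $c$ such that
\[ \Aut X_\Gamma=N(\Gamma)/\Gamma \]
for every $F$, $\infty$ and $B$, and every congruence group $\Gamma$ for which
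$X_\Gamma$ has genus at least $cq^3$.
\end{thm}

This is a special case of the following result, in which the morphism is not
assumed to be separable.

\begin{thm}\label{thm:mor}
There is an absolute, effectively computable constant $c$ with the following
property. Let $\Gamma_1,\Gamma_2$ be congruence groups for the same $F$ and
$\infty$, in possibly different quaternion algebras, and let $g_i$ be the genus
of $X_{\Gamma_i}$. If $g_1\geq2$ and
\[ g_2\geq c\cdot\max\{q^3,\ (\log g_1)^7\}, \]
then every nonconstant morphism $X_{\Gamma_1}\to X_{\Gamma_2}$ is modular.
\end{thm}

In particular, once the genus exceeds a fixed multiple of $q^3$, the curve
$X_\Gamma$ determines $\Gamma$ up to conjugacy. The bound is small and explicit
when the level and the discriminant avoid a small place $x$: it is then enough
that $g_2\geq(|x|+2)^3$, where $|x|$ is the order of the residue field
(Theorem~\ref{thm:explicit}).

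As in the work of Ogg \cite{ogg}, Kenku--Momose \cite{ke-mo} and
Baker--Hasegawa \cite[Lemmas 3.1 and 3.3]{ba-ha}, we use the commutation of an
automorphism $u$ with a Hecke operator $T$ on the Jacobian. Those authors apply
$uT-Tu$ to a divisor involving a cusp, and obtain a function of small degree.
In our setting there may be no cusps, the usual Hecke operators need not act on
$X_\Gamma$, and the endomorphism algebra of the Jacobian need not be
commutative. We work instead with a Hecke correspondence coming from $G$. Its
eigenvalues are unchanged by twisting, and this makes it commute with every
morphism on cohomology. Its graph has negative self-intersection in large
genus, so the commutation holds for the correspondences themselves. A local
argument on $\Omega$ then shows that the morphism is modular.

The paper is arranged as follows. In Section~\ref{sec:hecke} we define the
correspondences, and in Section~\ref{sec:comm} we show that morphisms respect
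them. In Section~\ref{sec:lift} we lift such morphisms to $\Omega$. In
Section~\ref{sec:small} we find a place at which these arguments apply, and
deduce Theorems~\ref{thm:aut} and~\ref{thm:mor}.

\medskip

We make no claim about modular curves over number fields. Our argument uses the
fact that the automorphic representations occurring in $H^1(X_\Gamma)$ are
Steinberg at $\infty$, so that none of them is dihedral. We also do not know
whether the dependence on $q$ in Theorem~\ref{thm:aut} can be removed.

\section{Hecke correspondences on $X_\Gamma$}\label{sec:hecke}

We will use the strong approximation theorem \cite[Ch.~III, \S4]{vig}
repeatedly: if $B$ is split at a place $y$, then $G(F)$ is dense in the group
of adelic points of $G$ away from $y$.

Let $\Gamma$ be a congruence group. Let $\Gamma^1$ be its inverse image in
$G(F)$, and let $U_\Gamma$ be the closure of $\Gamma^1$ in $G(\A_f)$. If $U$ is
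as in the definition of a congruence group, then strong approximation gives
$U_\Gamma=\Gamma^1U$. Hence $U_\Gamma$ is a compact open subgroup normalized by
$\Gamma$, and $G(F)\cap U_\Gamma=\Gamma^1$. We write $[z]$ for the image in
$X_\Gamma$ of a point $z\in\Omega$.

For a place $x$ at which $B$ is split, let $\TT_x$ be the Bruhat--Tits tree of
$B_x^\times/F_x^\times\cong\PGL_2(F_x)$. We say that a place $x\neq\infty$ is
\emph{good} for $\Gamma$ if $B$ is split at $x$, the group $\Gamma$ fixes a
vertex $v$ of $\TT_x$, and $U_\Gamma$ contains the stabilizer
$U_x\cong\SL_2(\mathcal O_x)$ of $v$ in $G(F_x)$.

Fix a good place $x$, and put $Q=|x|$. We have $U_\Gamma=U_x\times U^x$, where
$U^x$ has trivial component at $x$. Put
\[ \Lambda^1=G(F)\cap\bigl(G(F_x)\times U^x\bigr). \]
By strong approximation, $\Lambda^1$ is dense in $G(F_x)$, and it is also dense
in $G(K)=\SL_2(K)$. It is normalized by $\Gamma$, so the product of $\Gamma$
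with the image of $\Lambda^1$ is a countable subgroup $\Lambda$ of
$B^\times/F^\times$. The stabilizer of $v$ in $\Lambda$ is $\Gamma$, and the
orbit of $v$ consists of all vertices $w$ at even distance from $v$. For each
such $w$ choose $\lambda_w\in\Lambda$ with $\lambda_wv=w$. For $n\geq1$ define
\[ S_n[z]=\sum_{\operatorname{dist}(v,w)=2n}[\lambda_w^{-1}z]. \]
This divisor is independent of the choices, and its degree is
$d_n=Q^{2n-1}(Q+1)$.

\begin{lem}\label{lem:Z}
The correspondence $S_n$ is given by an irreducible reduced curve
$Z_n\subset X_\Gamma\times X_\Gamma$. This curve is symmetric, has degree $d_n$
over each factor, and relates cusps only to cusps. Moreover,
\begin{equation}\label{eq:rec}
S_1^2=S_2+(Q-1)S_1+d_1,\qquad S_1S_2=S_3+(Q-1)S_2+Q^2S_1.
\end{equation}
\end{lem}

\begin{proof}
Since $\Gamma^1$ is dense in $U_x$, the group $\Gamma$ is transitive on the
vertices at distance $2n$ from $v$. Let $w$ be one of them, with stabilizer
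$\Gamma_w\subset\Gamma$. Both $\Gamma_w$ and $\lambda_w^{-1}\Gamma_w\lambda_w$
have index $d_n$ in $\Gamma$. So $z\mapsto[z]$ and $z\mapsto[\lambda_w^{-1}z]$
define two morphisms $X_{\Gamma_w}\to X_\Gamma$ of degree $d_n$, and under each
of them the cusps are exactly the inverse images of the cusps. Let $Z_n$ be the
image of $X_{\Gamma_w}$ in the product. For $z$ outside a countable set the
stabilizer of $z$ in $\Lambda$ is trivial, and then the $d_n$ points of
$S_n[z]$ are distinct. Therefore $X_{\Gamma_w}\to Z_n$ is birational. The curve
$Z_n$ is symmetric because $\lambda v$ and $\lambda^{-1}v$ have the same
distance from $v$. Finally, the coefficient of $S_m$ in $S_1S_n$ is the number
of vertices at distance $2n$ from $v$ and at distance $2$ from a given vertex
whose distance from $v$ is $2m$. Counting these in a $(Q+1)$-regular tree gives
\eqref{eq:rec}.
\end{proof}

From now on we write $S$ and $d$ for $S_1$ and $d_1=Q(Q+1)$, and we write
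$Z_\Gamma$ for $Z_1$.

\section{Morphisms respect the curve $Z_\Gamma$}\label{sec:comm}

Let $\Fbar$ be the algebraic closure of $F$ in $\Ci$, and put
$\mathcal G=\Aut(\Fbar/F)$. Fix a prime $\ell\neq p$ and an isomorphism of
$\Ql$ with the complex numbers. We write $H^1$ for geometric \'etale cohomology
with coefficients in $\Ql$. We need the following description of the cohomology
of our curves.

\begin{thm}[Drinfeld; Laumon--Rapoport--Stuhler]\label{thm:coh}
Let $\KK$ be a sufficiently small compact open subgroup of $B^\times(\A_f)$.
There is a smooth projective curve $M$ over $F$ such that $M_{\Ci}$ is the
completion of $B^\times\backslash(\Omega\times B^\times(\A_f)/\KK)$. As a
module for the Hecke algebra and for $\mathcal G$, the space $H^1(M)$ is a
direct sum of terms $\pi_f^{\KK}\otimes\sigma_\pi$. Here $\pi$ is a cuspidal
automorphic representation of $B^\times$ which is Steinberg at $\infty$, and
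$\sigma_\pi$ is an irreducible two-dimensional representation of $\mathcal G$
with the following properties.
\begin{enumerate}
\item[(a)] The image of the inertia group at $\infty$ contains a nontrivial
unipotent element.
\item[(b)] If $B$ and $\pi$ are unramified at $x$, then so is $\sigma_\pi$. The
ratio $\alpha/\beta$ of its Frobenius eigenvalues at $x$ is, up to inversion,
the ratio of the Satake parameters of $\pi_x$, and $|\alpha/\beta|=1$.
\end{enumerate}
\end{thm}

For $B=M_2(F)$ this is proved in \cite{dr1}; see also \cite{ge-re}. For a
division algebra, the uniformization is in \cite{bl-st} and the cohomology is
computed in \cite[\S14]{lrs}. In that case $\sigma_\pi$ is, up to
normalization, Drinfeld's representation for the Jacquet--Langlands transfer of
$\pi$ \cite[\S14]{jl}.

The next lemma is the argument used by Ribet \cite{rib} for classical modular
forms without complex multiplication.

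\begin{lem}\label{lem:twist}
Let $\sigma$ and $\sigma'$ be irreducible two-dimensional representations of
$\mathcal G$ over $\Ql$ satisfying {\rm(a)}, and let $\mathcal H$ be an open
normal subgroup of $\mathcal G$. Then $\sigma|_{\mathcal H}$ is irreducible. If
$\sigma|_{\mathcal H}\cong\sigma'|_{\mathcal H}$, then $\sigma'$ is the twist
of $\sigma$ by a character.
\end{lem}

\begin{proof}
By Clifford's theorem $\sigma|_{\mathcal H}$ is semisimple. It is not a sum of
two characters, since $\sigma(\mathcal H)$ contains a power of the unipotent
element in (a). If the two restrictions are isomorphic, then
$\Hom_{\mathcal H}(\sigma,\sigma')$ is a line. The group $\mathcal G$ acts on
this line by a character $\chi$, and $\sigma'\cong\sigma\otimes\chi$.
\end{proof}

For the rest of this section and the next, $\Gamma_1$ and $\Gamma_2$ are
congruence groups in quaternion algebras $B_1$ and $B_2$, the place $x$ is good
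for both, and the curves $X_i=X_{\Gamma_i}$ have genus at least $2$. We let
$\varphi\colon X_1\to X_2$ be a nonconstant morphism.

\begin{prop}\label{prop:comm}
The map $\varphi^*\colon H^1(X_2)\to H^1(X_1)$ commutes with $S$. The
eigenvalues of $S$ on $H^1(X_i)$ are real and at least $-(Q+1)$.
\end{prop}

\begin{proof}
Consider first one group $\Gamma=\Gamma_i$. Let
$\KK_x\cong\GL_2(\mathcal O_x)$ be the maximal compact subgroup of $B_x^\times$
fixing $v$. Choose $\KK=\KK_x\times\KK^x$ so small that Theorem~\ref{thm:coh}
applies, that $\KK\cap G(\A_f)\subset U_\Gamma$, and that the reduced norms of
the elements of $\KK$ are congruent to $1$ at some place. The reduced norm of
an element of $\Gamma'=B^\times\cap\KK$ is a unit away from $\infty$, hence a
constant, hence $1$. Thus $\Gamma'$ is a subgroup of finite index in
$\Gamma^1$. Replacing $\KK$ by the intersection of its finitely many
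$\Gamma$-conjugates, we may assume that $\Gamma$ normalizes $\Gamma'$. The
completion $X'$ of $\Gamma'\backslash\Omega$ is then a component of $M_{\Ci}$,
and $X_\Gamma$ is the quotient of $X'$ by a finite group.

Let $\varpi$ be a uniformizer at $x$, and let $\mathcal S$ be the Hecke
operator on $M$ defined by the double coset
$\KK_x\operatorname{diag}(\varpi,\varpi^{-1})\KK_x$. This double coset is the
union of the cosets $h_w\KK_x$, where $w$ runs through the vertices at distance
$2$ from $v$, and $h_w\in G(F_x)$ takes $v$ to $w$. By strong approximation we
may choose $\lambda_w$ in $G(F)$ with component away from $x$ and $\infty$
lying in $\KK^x$. Then $\lambda_w^{-1}h_w\in\KK$, so $(z,h_w)$ and
$(\lambda_w^{-1}z,1)$ define the same point of $M$. It follows that
$\mathcal S$ preserves $X'$, and that under the inclusions
\[ H^1(X_\Gamma)\subset H^1(X')\subset H^1(M) \]
it restricts to $S$. In the spherical Hecke algebra we have
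$\mathcal S=T_x^2R_x^{-1}-(Q+1)$, where $T_x$ and $R_x$ correspond to
$\operatorname{diag}(\varpi,1)$ and $\operatorname{diag}(\varpi,\varpi)$. By
(b), the operator $\mathcal S$ therefore acts on $\pi_f^\KK\otimes\sigma_\pi$
as the scalar
\begin{equation}\label{eq:eigen}
Q\Bigl(\frac{\alpha}{\beta}+\frac{\beta}{\alpha}\Bigr)+Q-1.
\end{equation}
Since $|\alpha/\beta|=1$, this proves the second assertion.

Now let $M_i$ and $X_i'$ be the curves so obtained from $\Gamma_i$. A
nonconstant morphism from a projective curve to a curve of genus at least $2$
has no infinitesimal deformations, because the pull-back of the tangent bundle
has negative degree. So if both curves are defined over $\Fbar$, then so is the
morphism. We apply this first to the automorphisms of $X_i'$, which gives
models of the $X_i$ over $\Fbar$, and then to $\varphi$. Hence there is an open
normal subgroup $\mathcal H$ of $\mathcal G$ for which $\varphi^*$ and the two
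inclusions $H^1(X_i)\subset H^1(M_i)$ are equivariant.

By Lemma~\ref{lem:twist}, the $\mathcal H$-module $H^1(M_1)\oplus H^1(M_2)$ is
semisimple, and the representations $\sigma_\pi$ contributing to any one of its
isotypic components are twists of each other. The number \eqref{eq:eigen} is
unchanged by twisting. So $\mathcal S$ is a scalar on each isotypic component,
and it commutes with every $\mathcal H$-equivariant map between submodules.
\end{proof}

Recall the following formula for correspondences $Y,Y'$ on a smooth projective
curve $X$. If $Y$ has degree $a$ over both factors and $Y'$ has degree $a'$
over both factors, then
\begin{equation}\label{eq:lef}
Y\cdot Y'=2aa'-\tr\bigl(Y\circ{}^tY'\mid H^1(X)\bigr).
\end{equation}

\begin{prop}\label{prop:neg}
If $x$ is good for $\Gamma$ and $X_\Gamma$ has genus $g\geq(Q+2)^3$, then
$Z_\Gamma\cdot Z_\Gamma<0$.
\end{prop}

\begin{proof}
Let $s_1,\dots,s_{2g}$ be the eigenvalues of $S$ on $H^1(X_\Gamma)$. Suppose
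that $Z_\Gamma\cdot Z_\Gamma\geq0$. By \eqref{eq:lef} this means that
$\sum s_j^2\leq2d^2$.

Each $Z_n$ is an irreducible curve other than the diagonal, so its intersection
number with the diagonal is nonnegative. Thus $\tr S_n\leq2d_n$, and in
particular
\[ \sum s_j\leq2d,\qquad \tr S_3\leq2Q^4d. \]
From \eqref{eq:rec} we find
\[ S_3=S^3-2(Q-1)S^2-(Q^2+3Q-1)S+(Q-1)d. \]
Proposition~\ref{prop:comm} gives $s_j^3\geq-(Q+1)s_j^2$. Taking traces, we
obtain
\[ 2Q^4d\ \geq\ -(3Q-1)\cdot2d^2-(Q^2+3Q-1)\cdot2d+2g(Q-1)d. \]
After division by $2d$ this reads $g(Q-1)\leq Q^4+3Q^3+3Q^2+2Q-1$. Therefore
\[ g\leq Q^3+4Q^2+7Q+9+\frac{8}{Q-1}<(Q+2)^3, \]
contrary to the hypothesis.
\end{proof}

\begin{cor}\label{cor:respect}
If $X_2$ has genus at least $(Q+2)^3$, then
$(\varphi\times\varphi)(Z_{\Gamma_1})=Z_{\Gamma_2}$.
\end{cor}

\begin{proof}
Let $n=\deg\varphi$. The cycle $Y=(\varphi\times\varphi)_*Z_{\Gamma_1}$ is a
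positive multiple of an irreducible curve. It has degree $nd$ over both
factors, and by Proposition~\ref{prop:comm} it acts on $H^1(X_2)$ as
$\varphi_*S\varphi^*=nS$. So \eqref{eq:lef} and Proposition~\ref{prop:neg} give
\[ Y\cdot Z_{\Gamma_2}=n\,Z_{\Gamma_2}\cdot Z_{\Gamma_2}<0. \]
Two distinct irreducible curves on a smooth surface cannot have negative
intersection number, so $Y$ is supported on $Z_{\Gamma_2}$.
\end{proof}

\section{Lifting to $\Omega$}\label{sec:lift}

In characteristic zero, the uniformization of a modular curve can be recovered
from a Hecke correspondence by means of the Schwarzian derivative (see Ihara
\cite{iha}). The proof below replaces the Schwarzian by an argument that is
valid in every characteristic and that allows inseparable maps.

\begin{prop}\label{prop:lift}
If $(\varphi\times\varphi)(Z_{\Gamma_1})=Z_{\Gamma_2}$, then $\varphi$ is
modular.
\end{prop}

\begin{proof}
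Let $\Lambda_i^1$ and $\Lambda_i$ be the groups attached to $\Gamma_i$ in
Section~\ref{sec:hecke}, and let $e$ be the inseparable degree of $\varphi$.
Avoiding a countable set, we can choose $z_1,z_2\in\Omega$ such that
$\varphi[z_1]=[z_2]$, each $z_i$ has trivial stabilizer in $\Gamma_i$, and
$\varphi$ has ramification index $e$ at $[z_1]$. The map $\Omega\to X_i$ is a
local isomorphism at $z_i$. So on a small closed disc $D\subset\Omega$ about
$z_1$ there is an analytic function $f\colon D\to\Omega$ such that
\[ \varphi[z]=[f(z)], \]
and $f-z_2$ has a zero of order $e$ at $z_1$. Let $\mathcal N$ be a polydisc
about the identity in $\SL_2(\Ci)$, with three of the matrix entries as
coordinates, so small that its elements preserve $D$.

\smallskip
\emph{Step 1. For each $\lambda\in\Lambda_1^1\cap\mathcal N$ there is a
$\nu\in\Lambda_2$ with $f\circ\lambda=\nu\circ f$.}
For $z\in D$, the points $[z]$ and $[\lambda z]$ are joined by a finite chain
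in which consecutive points are related by $Z_{\Gamma_1}$. Applying $\varphi$,
we see that $[f(z)]$ and $[f(\lambda z)]$ are joined by a chain for
$Z_{\Gamma_2}$. This chain contains no cusp, by Lemma~\ref{lem:Z}. Hence
$f(\lambda z)\in\Lambda_2f(z)$. As $\Lambda_2$ is countable and $D$ is not, a
single $\nu$ satisfies $f(\lambda z)=\nu f(z)$ for infinitely many $z$. It then
does so for all $z\in D$, because a nonzero analytic function on $D$ has only
finitely many zeros.

\smallskip
\emph{Step 2. There is a $\tau\in\PGL_2(\Ci)$ with $f(z)=\tau(z^e)$.}
For $\lambda\in\mathcal N$, the function $f\circ\lambda$ is a linear fractional
transform of $f$ if and only if the four functions $1$, $f$, $f\circ\lambda$,
$f\cdot(f\circ\lambda)$ are linearly dependent. This holds if and only if
\[ \det\bigl(1,\ f(y_j),\ f(\lambda y_j),\ f(y_j)f(\lambda y_j)
   \bigr)_{1\leq j\leq4}=0 \]
for all $y_1,\dots,y_4\in D$. For fixed $y_j$ the determinant is an analytic
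function of $\lambda\in\mathcal N$. It vanishes on $\Lambda_1^1\cap\mathcal N$
by Step~1, and so on $\SL_2(K)\cap\mathcal N$ by density. In our coordinates
the latter set is a product of three infinite sets. The determinant therefore
vanishes on all of $\mathcal N$.

Now $\mathcal N$ contains an element acting as $z\mapsto z_1+t(z-z_1)$, for
some $t$ which is not a root of unity. Put
\[ \psi(w)=\frac{1}{f(z_1+w)-z_2}=\sum_{n\geq-e}b_nw^n,\qquad b_{-e}\neq0. \]
Then $\psi(tw)$ is a linear fractional transform of $\psi(w)$. Both functions
have a pole at $w=0$, so $\psi(tw)=a\psi(w)+b$ for some constants $a,b$.
Comparing coefficients gives $a=t^{-e}$, and then $b_n=0$ for $n\neq0,-e$.
Since $e$ is a power of $p$, we have $(z-z_1)^e=z^e-z_1^e$, and the claim
follows.

\smallskip
\emph{Step 3. The element $\tau$ lies in $\PGL_2(K)$.}
Let $\lambda^{(e)}$ denote the matrix whose entries are the $e$-th powers of
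those of $\lambda$. Steps 1 and 2 show that
$\tau\lambda^{(e)}\tau^{-1}\in\PGL_2(K)$ for
$\lambda\in\Lambda_1^1\cap\mathcal N$. By density the same is true for all
$\lambda\in\SL_2(K)\cap\mathcal N$. Let $a\in\{0,1,\infty\}\subset\P^1(K)$.
Taking for $\lambda$ a nontrivial unipotent element fixing $a$, we see that
$\tau(a)$ is the only fixed point of an element of $\PGL_2(K)$. Thus $\tau(a)$
is purely inseparable over $K$. Taking for $\lambda$ an element with exactly
two fixed points, one of them $a$, we see in the same way that $\tau(a)$ is
separable over $K$. So $\tau$ sends $0$, $1$ and $\infty$ into $\P^1(K)$, as
required.

\smallskip
\emph{Step 4. Conclusion.}
Put $\Omega'=\Ci\setminus K^{1/e}$, which is the Drinfeld half plane of the
local field $K^{1/e}$. It is connected, and $D\subset\Omega'\subset\Omega$. The
identity
\begin{equation}\label{eq:global}
\varphi[z]=[\tau(z^e)]
\end{equation}
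holds on $D$, and therefore on $\Omega'$.

Suppose that $e>1$, and take $a\in K^{1/e}\setminus K$. The left side of
\eqref{eq:global} is continuous at $a$, since $a\in\Omega$. On the other hand,
the limit set of $\Gamma_2$ is all of $\P^1(K)$, being nonempty, closed, and
stable under the dense subgroup $\Lambda_2^1$ of $\SL_2(K)$, which
commensurates $\Gamma_2$. So every $\Gamma_2$-orbit in $\Omega$ accumulates at
$\tau(a^e)$. The right side of \eqref{eq:global} thus takes every non-cuspidal
value in every neighbourhood of $a$, which is a contradiction.

Hence $e=1$. For $\gamma\in\Gamma_1$, equation \eqref{eq:global} now gives
$\tau\gamma z\in\Gamma_2\tau z$ for all $z\in\Omega$. Since $\Gamma_2$ is
countable, it follows that $\tau\gamma\tau^{-1}\in\Gamma_2$.
\end{proof}

Combining this with Corollary~\ref{cor:respect}, we obtain:

\begin{thm}\label{thm:explicit}
Let $x$ be a place which is good for $\Gamma_1$ and $\Gamma_2$. If
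$X_{\Gamma_2}$ has genus at least $(|x|+2)^3$, then every nonconstant morphism
$X_{\Gamma_1}\to X_{\Gamma_2}$ is modular.
\end{thm}

\begin{rem}
Let $\Gamma\subset\PGL_2(\F_q[T])$ contain the principal congruence subgroup of
level $\mathfrak n$. Every prime not dividing $\mathfrak n$ is good for
$\Gamma$. So unless $T^q-T$ divides $\mathfrak n$, the curve $X_\Gamma$ has no
exceptional automorphism as soon as its genus is at least $(q+2)^3$. For $q=2$
this bound is $64$.
\end{rem}

\section{Existence of a small good place}\label{sec:small}

To apply Theorem~\ref{thm:explicit} in general, we must bound the genus $g_F$
of $F$, and the number of places which are not good, in terms of the genus $g$
of $X_\Gamma$. We do this by estimating the covolume of $\Gamma$ from both
sides.

Let $V$ be the set of $\Gamma$-orbits of vertices of $\TT_\infty$. Give the
orbit of a vertex $w$ the weight $1/\#\Gamma_w$, and let $\mu(\Gamma)$ be the
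total weight, which is finite. We define $\mu$ in the same way for lattices in
$\SL_2(K)$. Passing to a subgroup of index $n$ multiplies $\mu$ by $n$.
Averaging over the neighbours of a vertex defines a self-adjoint operator $A$
on the weighted space $L^2(V)$.

\begin{thm}[Drinfeld \cite{dr2}]\label{thm:ram}
If $\Gamma$ is a congruence group and $\psi\in L^2(V)$ is orthogonal to the
constants, then
\[ \langle A\psi,\psi\rangle\leq
   \frac{2\sqrt{|\infty|}}{|\infty|+1}\,\langle\psi,\psi\rangle
   \leq\frac{17}{18}\,\langle\psi,\psi\rangle. \]
\end{thm}

This is the usual combinatorial form of the Ramanujan bound. Indeed, after
passing to a subgroup $B^\times\cap\KK$ of finite index, $L^2(V)$ embeds in a
space of square-integrable automorphic functions on $B^\times$. The
one-dimensional constituents contribute the eigenvalues $\pm1$, and by
connectedness the eigenvalue $1$ belongs only to the constants. The continuous
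spectrum is tempered, and so are the remaining discrete constituents by
\cite{dr2} and \cite[\S14]{jl}.

The idea of bounding the genus from below by a spectral gap is due to Zograf
\cite{zog}. A graph-theoretic version for the gonality of Drinfeld modular
curves was given by Cornelissen, Kato and Kool \cite{ckkool}.

\begin{lem}\label{lem:upper}
We have $\mu(\Gamma)\leq37(2g+1)$.
\end{lem}

\begin{proof}
Let $Y$ be the simple graph on $V$ in which two distinct orbits are joined if
they contain adjacent vertices. It is connected. We first show that
$H_1(Y,\Z)$ has rank at most $2g$. Fix a vertex $w_0$ of $\TT_\infty$, and send
$\gamma\in\Gamma$ to the image in $Y$ of the path from $w_0$ to $\gamma w_0$.
This defines a homomorphism from $\Gamma$ to the free abelian group
$H_1(Y,\Z)$, and it is surjective because paths in $Y$ can be lifted. If the
rank is at least $b$, we get a surjection $\Gamma\to(\Z/\ell\Z)^b$ which kills
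all elements of finite order. Now stabilizers of points of $\Omega$ are finite.
Stabilizers of cusps are torsion groups: their elements are conjugate to maps
$z\mapsto az+a'$, where $a\in F^\times$ is a unit away from $\infty$ and hence
a constant. The covering of $\Gamma\backslash\Omega$ defined by the kernel is
therefore \'etale, and split near the cusps. It extends to a connected \'etale
covering of $X_\Gamma$ with group $(\Z/\ell\Z)^b$, which is algebraic by rigid
GAGA. Hence $b\leq2g$.

Put $\mu=\mu(\Gamma)$, and choose a spanning tree of $Y$. This tree has a
vertex whose removal leaves only components of weight at most $\mu/2$. To find
one, start anywhere and keep stepping into the component of weight greater than
$\mu/2$. The walk never turns back, and it must stop because the total weight
is finite. Let $W$ consist of such a vertex, together with one endpoint of each
edge of $Y$ outside the tree. Then $W$ has at most $2g+1$ elements, so its
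weight $\omega$ is at most $2g+1$. Every component $C$ of $Y\setminus W$ has
weight $\mu_C\leq\mu/2$.

All neighbours of $C$ lie in $C\cup W$. Writing $1_C$ and $1_W$ for the
characteristic functions, we deduce from Theorem~\ref{thm:ram} that
\[ \langle A1_W,1_C\rangle=\langle(1-A)1_C,1_C\rangle
   \geq\frac1{18}\Bigl(\mu_C-\frac{\mu_C^2}{\mu}\Bigr)\geq\frac{\mu_C}{36}. \]
Summing over $C$ gives $\omega=\langle A1_W,1\rangle\geq(\mu-\omega)/36$, so
that $\mu\leq37\omega$.
\end{proof}

\begin{lem}\label{lem:lower}
Let $k$ be the number of places $y\neq\infty$ with $|y|\geq4$ which are not
good for $\Gamma$. Then
\[ \mu(\Gamma)\geq\frac{4}{27}\,q^{-3}\Bigl(\frac54\Bigr)^{g_F}2^{k/2}. \]
\end{lem}

\begin{proof}
Let $R$ be the set of places at which $B$ is ramified. For
$y\notin R\cup\{\infty\}$ the group $\Gamma$ is relatively compact in
$\PGL_2(F_y)$, so it fixes a vertex of $\TT_y$ or the midpoint of an edge. Let
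$\Sigma$ be the set of those $y$ for which it fixes no vertex. Let $P_y$ be the
stabilizer in $G(F_y)$ of a fixed vertex if $y\notin\Sigma$, and of the fixed
midpoint if $y\in\Sigma$. For $y\in R$ put $P_y=G(F_y)$. For almost all $y$ the
group $U_\Gamma$ contains the standard subgroup $\SL_2(\mathcal O_y)$, which
fixes only the standard vertex. Hence $\Sigma$ is finite, and
$P=\prod_{y\neq\infty}P_y$ is a compact open subgroup of $G(\A_f)$ containing
$U_\Gamma$. Since $G$ has Tamagawa number one \cite[Ch.~III]{vig}, the lattice
$\Gamma_P=G(F)\cap P$ satisfies the mass formula
\[ \mu(\Gamma_P)=2q^{3g_F-3}\zeta_F(2)
   \prod_{y\in R}(|y|-1)\prod_{y\in\Sigma}(|y|+1). \]
By strong approximation, $\Gamma^1$ has index $[P:U_\Gamma]$ in $\Gamma_P$.

Let $E$ be the set of places $y\notin R\cup\Sigma\cup\{\infty\}$ such that
$|y|\geq4$ and $P_y\not\subset U_\Gamma$. Every place counted by $k$ lies in
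$R\cup\Sigma\cup E$. We claim that
\begin{equation}\label{eq:index}
[P:U_\Gamma]\geq2^{\#E/2}.
\end{equation}
Consider the complex permutation representation of $P$ on $P/U_\Gamma$. For
$y\in E$ the normal subgroup $P_y$ fixes no coset, so its invariants have at
most half the total dimension. By averaging, there is an irreducible
constituent on which at least half of the groups $P_y$, $y\in E$, act
nontrivially. This constituent is a tensor product of irreducible
representations of the factors of $P$. When $|y|\geq4$ the group
$\SL_2(\mathcal O_y)$ is perfect, so its nontrivial irreducible representations
have dimension at least $2$. This proves \eqref{eq:index}.

Next, the image of $\Gamma^1$ in $\Gamma$ is the kernel of the reduced norm
$\Gamma\to F^\times/F^{\times2}$. The values of this map have even valuation
outside $R\cup\Sigma\cup\{\infty\}$. Let $h$ be the order of the $2$-torsion
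subgroup of the divisor class group of $F$. There are at most $2h$ square
classes whose valuation is even everywhere. So the image of $\Gamma^1$ has
index at most $2^{\#R+\#\Sigma+2}h$ in $\Gamma$. Passing from $\Gamma^1$ to its
image does not decrease $\mu$. Keeping only the Euler factors of $\zeta_F(2)$
at $R$, we conclude that
\[ \mu(\Gamma)\geq\frac{q^{3g_F-3}}{2h}\cdot2^{\#E/2}
   \prod_{y\in R}\frac{|y|-1}{2(1-|y|^{-2})}\prod_{y\in\Sigma}\frac{|y|+1}{2}. \]

Each factor in the two products exceeds $\sqrt2$ if $|y|\geq4$. The other
factors are at least $1$, except that a place $y\in R$ with $|y|=2$ contributes
$2/3$. If $q\geq3$ there is no such place, and the lemma follows from
$h\leq4^{g_F}$. If $q=2$, then $h\leq2^{g_F}$, and by the Weil bound there are
at most $3+2\sqrt2\,g_F$ places with $|y|=2$. The lemma then follows from the
inequality $4\cdot(2/3)^{2\sqrt2}>5/4$.
\end{proof}

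\begin{cor}\label{cor:bound}
We have $(5/4)^{g_F}\,2^{k/2}\leq250\,q^3(2g+1)$.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:mor}]
Suppose that there is a nonconstant morphism $X_{\Gamma_1}\to X_{\Gamma_2}$, so
that $g_1\geq g_2$. Let $k_i$ be the number $k$ for $\Gamma_i$. We take
$c\geq8$, so that $8q^3\leq g_2$ and $\log g_1\leq g_2^{1/7}$.
Corollary~\ref{cor:bound} gives an absolute constant $c_1$ such that
\[ g_F\leq c_1\log g_2,\qquad k_1+k_2\leq c_1\log g_1\leq c_1g_2^{1/7}. \]
Let $n\geq1$ be the largest integer with $q^n\leq g_2^{1/3}/2$, and put
$Q=q^n$. Then
\[ (Q+2)^3\leq g_2,\qquad Q^2\geq qQ>g_2^{1/3}/2,\qquad n\leq\log g_2. \]
By the Weil bound \cite[Cor.~5.2.10]{sti}, the number of places of $F$ of
degree $n$ is at least
\[ \frac{Q-(2+7g_F)\sqrt Q}{n}. \]
If $c$, and hence $g_2$, exceeds a suitable absolute constant, then $Q\geq4$
and this number is at least
\[ \frac{Q}{2n}\geq\frac{g_2^{1/6}}{3\log g_2}>c_1g_2^{1/7}+1\geq k_1+k_2+1. \]
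So some place $x\neq\infty$ with $|x|=Q$ is good for both $\Gamma_1$ and
$\Gamma_2$, and Theorem~\ref{thm:explicit} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aut}]
Take $\Gamma_1=\Gamma_2=\Gamma$. Since $g/(\log g)^7$ tends to infinity, the
hypothesis of Theorem~\ref{thm:mor} holds once $g$ exceeds a sufficiently large
absolute multiple of $q^3$. An automorphism of $X_\Gamma$ is then induced by
some $\tau\in\PGL_2(K)$ with $\tau\Gamma\tau^{-1}\subset\Gamma$. The index of
this inclusion is the degree of the automorphism, namely $1$. Therefore
$\tau\in N(\Gamma)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ba-ha} M.~Baker and Y.~Hasegawa,
Automorphisms of $X_0^*(p)$,
J. Number Theory \textbf{100} (2003), 72--87.

\bibitem{bl-st} A.~Blum and U.~Stuhler,
Drinfeld modules and elliptic sheaves,
in: Vector bundles on curves---new directions,
Lecture Notes in Math. \textbf{1649}, Springer, 1997.

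\bibitem{ckk} G.~Cornelissen, F.~Kato and A.~Kontogeorgis,
Discontinuous groups in positive characteristic and automorphisms of Mumford
curves, Math. Ann. \textbf{320} (2001), 55--85.

\bibitem{ckkool} G.~Cornelissen, F.~Kato and J.~Kool,
A combinatorial Li--Yau inequality and rational points on curves,
Math. Ann. \textbf{361} (2015), 211--258.

\bibitem{dlm} V.~Dose, G.~M.~Lido and P.~Mercuri,
Automorphisms of general modular curves, arXiv:2610.08998.

\bibitem{dr1} V.~G.~Drinfeld,
Elliptic modules, Math. USSR-Sb. \textbf{23} (1974), 561--592.

\bibitem{dr2} V.~G.~Drinfeld,
The proof of Petersson's conjecture for $\GL(2)$ over a global field of
characteristic $p$, Funct. Anal. Appl. \textbf{22} (1988), 28--43.

\bibitem{ge-re} E.-U.~Gekeler and M.~Reversat,
Jacobians of Drinfeld modular curves,
J. Reine Angew. Math. \textbf{476} (1996), 27--93.

\bibitem{iha} Y.~Ihara,
Schwarzian equations,
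J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{21} (1974), 97--118.

\bibitem{jl} H.~Jacquet and R.~P.~Langlands,
Automorphic forms on $\GL(2)$,
Lecture Notes in Math. \textbf{114}, Springer, 1970.

\bibitem{ke-mo} M.~A.~Kenku and F.~Momose,
Automorphism groups of the modular curves $X_0(N)$,
Compositio Math. \textbf{65} (1988), 51--80.

\bibitem{ko-ro} A.~Kontogeorgis and V.~Rotger,
On the non-existence of exceptional automorphisms on Shimura curves,
Bull. London Math. Soc. \textbf{40} (2008), 363--374.

\bibitem{lrs} G.~Laumon, M.~Rapoport and U.~Stuhler,
$\mathcal D$-elliptic sheaves and the Langlands correspondence,
Invent. Math. \textbf{113} (1993), 217--338.

\bibitem{ogg} A.~P.~Ogg,
\"Uber die Automorphismengruppe von $X_0(N)$,
Math. Ann. \textbf{228} (1977), 279--292.

\bibitem{pap} M.~Papikian,
On hyperelliptic modular curves over function fields,
Arch. Math. (Basel) \textbf{92} (2009), 291--302.

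\bibitem{rib} K.~A.~Ribet,
Twists of modular forms and endomorphisms of abelian varieties,
Math. Ann. \textbf{253} (1980), 43--62.

\bibitem{sch} A.~Schweizer,
Hyperelliptic Drinfeld modular curves,
in: Drinfeld modules, modular schemes and applications,
World Scientific, 1997, 330--343.

\bibitem{sti} H.~Stichtenoth,
Algebraic function fields and codes, 2nd ed.,
Graduate Texts in Math. \textbf{254}, Springer, 2009.

\bibitem{vig} M.-F.~Vign\'eras,
Arithm\'etique des alg\`ebres de quaternions,
Lecture Notes in Math. \textbf{800}, Springer, 1980.

\bibitem{zog} P.~Zograf,
A spectral proof of Rademacher's conjecture for congruence subgroups of the
modular group, J. Reine Angew. Math. \textbf{414} (1991), 113--116.

\end{thebibliography}

\end{document}
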